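\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbQ}{\mathbb Q}

\title{Bounding supertransitivity using the global index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a subfactor of index $\lambda>4$ whose standard invariant is not
Temperley-Lieb has supertransitivity $O(\log\lambda\,\log\log\lambda)$. If
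$\lambda$ has bounded degree over $\bbQ$, the bound improves to
$O(\log\log\lambda)$. The proof compares an analytic upper bound for the global
index with an arithmetic lower bound.
\end{abstract}

\maketitle

\section{Introduction}

In this paper, we bound the supertransitivity of a subfactor in terms of its
index. A subfactor is \emph{$r$-supertransitive} if its planar algebra agrees
with Temperley-Lieb through the $r$-box spaces, that is, if its principal graph
begins with an unbranched arm of length $r$. Our main result is the following.

\begin{thm}\label{thm:main}
There is an absolute constant $C$ with the following property. Suppose that a
subfactor has finite index $\lambda>4$ and that its standard invariant is not
Temperley-Lieb. Then its supertransitivity is at most
$$C\,\log\lambda\,\log\log\lambda .$$
If $\lambda$ is algebraic of degree $h$, then its supertransitivity is also at
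most
$$C\,h\,\log\log\lambda .$$
\end{thm}

Above index $4$, long initial arms are very rare. The 4442 spoke subfactor of
Morrison and Penneys \cite{MP} is $4$-supertransitive, the Asaeda-Haagerup
subfactor \cite{AH} is $5$-supertransitive, and the record of $7$ belongs to the
extended Haagerup subfactor \cite{BMPS}. Jones asked whether arbitrarily large
values occur \cite[Question 3.2.3]{Jon}; see also \cite[Question 2]{AMP}.

The published bounds that we know of restrict either the index or the shape of
the graph. The classification up to index $5\frac14$ \cite{AMP} gives the bound
$7$ in that range. Following Asaeda and Yasuda \cite{AY}, Calegari, Morrison and
Snyder \cite{CMS} used cyclotomicity of the index to rule out all but finitely
many translates of a fixed graph, and Calegari and Guo \cite{CG} allowed several
arms to grow. Theorem \ref{thm:main} makes no assumption on the graph. It is a
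counterpart of Wielandt's logarithmic bound on the transitivity of a permutation
group which does not contain the alternating group \cite{Wie}.

Our strategy is the classical one for permutation groups. High transitivity
makes the order of a group divisible by a large number, while a separate
argument shows that the order is small. For us, the order is replaced by the
\emph{global index} $D$, the sum of the squared dimensions of the even vertices
of the principal graph.

\begin{thm}\label{thm:upper}
There are absolute constants $n_0$ and $C$ with the following property. If a
subfactor of index $\lambda>4$ has supertransitivity exactly $n-1$, with
$n\geq n_0$, then it has finite depth and
$$\log D\leq C\,n\left(1+\frac{\log\log\lambda}{\log n}\right)\log\lambda .$$
\end{thm}

\begin{thm}\label{thm:arith}
Let $\cC$ be a unitary fusion category of global dimension $D$. Let $Y$ be a
simple summand of $Y'\otimes\overline{Y'}$ for some simple $Y'$, and let $d_Y$
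be its dimension. Then
\begin{enumerate}
\item $D^2/d_Y$ is an algebraic integer, and
\item every Galois conjugate of $d_Y$ has absolute value at least $1/D$.
\end{enumerate}
\end{thm}

The dimensions along the initial arm are the quantum integers $[1],\dots,[n]$.
Theorem \ref{thm:arith} therefore forces $\log D$ to be nearly quadratic in $n$,
whereas Theorem \ref{thm:upper} makes it nearly linear.

The proof of Theorem \ref{thm:upper} starts from inner products of quadratic
tangles, as in \cite{Jon,MP}. We turn these into operator norm estimates by the
multiplicity trick familiar from quasirandom groups \cite{Gow}. We then use a
spectral gap argument in the style of \.Zuk \cite{Zuk} and a version of an
entropy inequality of Pimsner and Popa \cite{PP}.

Theorem \ref{thm:arith}(1) is a weak form of the categorical version of
Kaplansky's sixth conjecture, which predicts that $d_Y$ divides $D$. For modular
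categories, even $d_Y^2$ divides $D$, by Etingof and Gelaki \cite{EG}. We first
show that braid group representations are integral, using harmonic maps to
buildings. Non-abelian Hodge theory was applied to these representations at the
infinite places by Godfard \cite{God}. Part (2) is a substitute for the Galois
symmetry of a modular $S$-matrix, and uses Drinfeld's action of the
Grothendieck-Teichm\"uller group on braided categories \cite{Dri}.

We do not settle Jones' question, since our bounds grow with the index. We have
not computed the constants, and they are certainly too large to detect the
number $7$.

\section{Background}

We write $A\ll B$ if $A\leq CB$ for an absolute constant $C$, and $A\asymp B$ if
$A\ll B\ll A$. We usually omit the symbol $\otimes$ between objects, and
identity morphisms in tensor products.

\subsection{Principal graphs}\label{sec:graphs}

Fix a subfactor of index $\lambda=\delta^2>4$ and supertransitivity exactly
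$n-1$. We always assume that $n$ exceeds a suitable absolute constant. The
subfactor is irreducible, so its bimodules form a unitary spherical $2$-category
generated by a simple object $X$. We write $\Tr$ for the spherical trace, $\tr$
for the normalized trace, and $\|x\|_2=\tr(x^*x)^{1/2}$.

Write $\delta=q+q^{-1}$ with $q>1$, and $[m]=(q^m-q^{-m})/(q-q^{-1})$. Let $X^m$
be an alternating product of $m$ copies of $X$ and $\overline X$, with the
shading dictated by context. Let $f_m$ denote both the Jones-Wenzl projection on
$X^m$ and its image. It has dimension $[m+1]$, and it is simple for $m<n$.

Let $\Gamma$ denote the principal graph and its adjacency operator, and let
$B_t$ be the set of vertices at depth at most $t$. If $U_m$ is the Chebyshev
polynomial with $U_m(\delta)=[m+1]$, then
$$U_m(\Gamma)_{Y,Z}=\dim\Hom(Z,Yf_m).$$

\begin{lem}\label{lem:seed}
We have $\delta\geq 2.006$. For every $s$, there are $Y\in B_{n+1}$ and
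$i\leq s$ with $\dim\End(Yf_i)\geq 1.003^{2s}/10$.
\end{lem}

\begin{proof}
At least two edges lead outwards from the vertex at depth $n-1$, and $\Gamma$ is
not a Dynkin diagram of type $D$. Hence $B_{n+1}$ contains a double edge next to
another edge, a spoke graph with arms $2,1,1,1$, or a spoke graph with arms
$6,2,1$. Each has at most $10$ vertices and norm greater than $2.006$. So
$\delta\geq2.006$, and $\|\Gamma^se_Y\|^2\geq 2.006^{2s}/10$ for one of these
vertices $Y$. Finally, $t^s$ is a sum of at most $2^s$ polynomials $U_i(t)$ with
$i\leq s$, and $\|U_i(\Gamma)e_Y\|^2=\dim\End(Yf_i)$.
\end{proof}

In particular $q\geq1.08$. Thus $[m+1]\asymp q^m$ and $\log q\asymp\log\lambda$.
The formula for theta nets \cite{KL} gives, for $0\leq i\leq a$,
\begin{equation}\label{eq:theta}
\theta(a,a,2i)=\frac{[a+i+1]!\,[a-i]!\,[i]!^2}{[a]!^2\,[2i]!}\asymp q^{a+i}.
\end{equation}

\subsection{Fusion categories and their centers}\label{sec:center}

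We use the following standard facts \cite{ENO,EGNO}. A fusion category, with any
braiding or spherical structure, is defined over a number field. It has finitely
many tensor autoequivalences up to isomorphism. Spherical dimensions are real
cyclotomic integers.

If $\cC$ is a unitary fusion category of global dimension $D$, then its center
$\cB$ is a unitary modular category of global dimension $D^2$. The twists
$\theta_Z$ of $\cB$ are roots of unity. Every simple object of $\cC$ is a
summand of an object in the image of the forgetful functor $F\colon\cB\to\cC$.
The right adjoint of $F$ sends $1$ to a commutative algebra $L\in\cB$, with
$\dim\Hom(1,L)=1$ and $F(L)\cong\bigoplus_Y Y\overline Y$ as an algebra.

We also need the \emph{killing property}. If we encircle an object of $\cB$ by
the loop $\sum_Zd_ZZ$, we obtain $D^2$ times the projection onto its
$1$-isotypic part.

\subsection{Unbounded monodromy and symmetric differentials}

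The next theorem comes from the harmonic maps to buildings of Gromov and Schoen
\cite{GS}. The differentials were constructed by Katzarkov \cite{Kat}; for their
functorial form, see \cite{Eys,BBT}. They are the power sums of the multivalued
$1$-form obtained by differentiating a pluriharmonic norm.

\begin{thm}\label{thm:harmonic}
Let $\cV$ be a semisimple local system, with coefficients in a finite extension
of $\bbQ_p$, on a smooth connected complex projective variety $M$. There are
holomorphic symmetric differentials
$P_j(\cV)\in H^0(M,\operatorname{Sym}^j\Omega^1_M)$, for $j\geq1$, such that
\begin{enumerate}
\item at each point, the $P_j(\cV)$ are the power sums of a multiset of
$\operatorname{rank}\cV$ cotangent vectors;
\item $P_j$ is additive under direct sums, and $P_j(g^*\cV)=g^*P_j(\cV)$ for a
morphism $g$ of such varieties with $g^*\cV$ semisimple;
\item if every $P_j(\cV)$ vanishes, then the monodromy of $\cV$ is bounded.
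\end{enumerate}
\end{thm}

\section{Bounding the global index with quadratic tangles}

In this section we prove Theorem \ref{thm:upper}. We first show that two arcs on
the boundary of an uncappable $n$-box are almost independent. This gives a
spectral gap. It also forces the valences of $\Gamma$ to grow very quickly with
the depth, until the Frobenius-Perron eigenvector becomes visible on a ball.

\subsection{Two arcs are almost independent}

For either shading there is a unit vector $S\in\Hom(1,X^{2n})$ killed by every
cap. Given an arc of $m$ consecutive strands, bend the other strands to view $S$
as a morphism $S_m\colon X^{2n-m}\to X^m$, and put $\rho_m=S_mS_m^*$. This is a
positive element of $\End(f_m)$ with $\Tr\rho_m=1$. Tracing off a strand at
either end gives $\rho_{m-1}$ for the shorter arc.

By supertransitivity, $\rho_m=f_m/[m+1]$ for $m<n$. Applying this to the
complementary arc shows that, for $m>n$, $\rho_m$ is a multiple of a projection
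onto a copy of $f_{2n-m}$. By Cauchy-Schwarz,
$\Tr\rho_n^2\leq\delta\Tr\rho_{n+1}^2$. Put $\rho_m^0=f_m/[m+1]$ for all $m$.
Since $\Tr(\rho_m-\rho_m^0)^2=\Tr\rho_m^2-1/[m+1]$, we get
\begin{equation}\label{eq:purity}
\Tr(\rho_m-\rho^0_m)^2\ll q^{m-2n+2}\qquad(0\leq m\leq 2n).
\end{equation}

Let $Y$ be a vertex, $x\in\End(Yf_a)$ and $y\in\End(Yf_b)$. Suppose
$\rho=ww^*\in\End(\overline{f_a}f_b)$, where $w$ has source $Z$. Rotate $w$ to
$v\colon f_a\to f_b\overline Z$, and define
$$\beta_\rho(x,y)=d_Y^{-1}\Tr(v\,x\,v^*\,y).$$
This is nonnegative when $x$ and $y$ are positive. Reading the same closed
diagram sideways gives
\begin{equation}\label{eq:sideways}
\beta_\rho(x,y)=d_Y^{-1}\Tr(\hat y\,\hat\rho\,\hat x),\qquad
\overline YY\xrightarrow{\ \hat x\ }f_a\overline{f_a}
\xrightarrow{\ \hat\rho\ }f_b\overline{f_b}\xrightarrow{\ \hat y\ }\overline YY,
\end{equation}
where the hats denote rotations. In particular $\beta_\rho$ is linear in $\rho$.
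We write $\beta$ and $\beta^0$ for the forms given by $\rho_{a+b}$ and
$\rho^0_{a+b}$. For $a,b<n$, both send $(x,1)$ to $\tr x$ and $(1,y)$ to
$\tr y$.

\begin{lem}\label{lem:indep}
Suppose $2a<n$ and $b<n$. Then
$$|\beta(x,y)-\beta^0(x,y)|\ll q^{b+1-n}\|x\|_2\|y\|_2 .$$
If $x$ and $y$ are positive, then $0\leq\beta^0(x,y)\ll\tr(x)\tr(y)$.
\end{lem}

\begin{proof}
Let $\rho=\rho_{a+b}-\rho^0_{a+b}$. Since $2a<n$, the object
$f_a\overline{f_a}$ is the sum of the distinct simple objects $f_{2i}$, for
$0\leq i\leq a$. So $\|\hat\rho\|$ is attained on one of them. Let
$w_i\colon f_{2i}\to f_a\overline{f_a}$ be the usual trivalent vertex, with
$a-i$ nested cups. Then $\hat\rho w_i$ is a rotation of
$\rho_{i+b}-\rho^0_{i+b}$, composed with a projection. By \eqref{eq:theta} and
\eqref{eq:purity},
$$\|\hat\rho\|^2\leq\max_i\frac{\Tr(\rho_{i+b}-\rho^0_{i+b})^2}{\theta(a,a,2i)}
\ll q^{b-a-2n+2}.$$
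By \eqref{eq:sideways},
$|\beta_\rho(x,y)|\leq\|\hat\rho\|\sqrt{[a+1][b+1]}\,\|x\|_2\|y\|_2$, which
gives the first claim. For the second, use $\rho^0_{a+b}\leq 1/[a+b+1]$ and
$\beta_1(x,y)=[a+1][b+1]\tr(x)\tr(y)$.
\end{proof}

\subsection{A spectral gap}

\begin{prop}\label{prop:gap}
Every $t\neq\pm\delta$ in the spectrum of $\Gamma$ on $\ell^2$ satisfies
$|t|\leq q^{3/4}+q^{-3/4}$.
\end{prop}

\begin{proof}
Put $\varphi_m=U_m/[m+1]$, $a=\lfloor(n-1)/2\rfloor$ and $b=n+1-a$. Let $\psi$
be a finitely supported real function on the vertices, and put
$\phi(Y)=\psi(Y)/d_Y$. Let $x_Y\in\End(Yf_a)$ and $y_Y\in\End(Yf_b)$ act as the
scalar $\phi(Z)$ on each summand $Z$. Then
\begin{equation}\label{eq:dirichlet}
\sum_Yd_Y^2\,\|x_Y-\phi(Y)\|_2^2=2\langle(1-\varphi_a(\Gamma))\psi,\psi\rangle,
\end{equation}
and likewise for $y_Y$. We also have
$$\sum_Yd_Y^2\,\beta_\rho(x_Y,y_Y)=\sum_{Z,Z'}\psi(Z)\psi(Z')\,
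\operatorname{trace}\big(\rho\text{ acting on }\Hom(Z',Z\overline{f_a}f_b)\big).$$
To see this, compute the trace in an orthonormal basis of paths from $Z$ through
$Y$ to $Z'$. An isometry $Z\to Yf_a$ gives an isometry $Y\to Z\overline{f_a}$
after taking the adjoint, rotating, and multiplying by $\sqrt{d_Y/d_Z}$. So the
paths through $Y$ contribute $d_Y^2\beta_\rho(p_Z,p_{Z'})/(d_Zd_{Z'})$, where
$p_Z$ and $p_{Z'}$ are the isotypic projections.

For $\rho_{n+1}$ and $\rho^0_{n+1}$, the right hand side equals
$\langle\varphi_{n-1}(\Gamma)\psi,\psi\rangle$ and
$\langle\varphi_{n+1}(\Gamma)\psi,\psi\rangle$ respectively. The difference
$\beta-\beta^0$ is unchanged when we subtract $\phi(Y)$ from both arguments.
Apply Lemma \ref{lem:indep} and \eqref{eq:dirichlet} to approximate
eigenvectors. For $t$ in the spectrum, we get
\begin{equation}\label{eq:zuk}
|\varphi_{n-1}(t)-\varphi_{n+1}(t)|\ll
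q^{3-n/2}\sqrt{(1-\varphi_a(t))(1-\varphi_b(t))}.
\end{equation}

The spectrum is symmetric and contained in $[-\delta,\delta]$. Suppose it
contains $t=u+u^{-1}$ with $q^{3/4}\leq u<q$, and put $\ell=\log(q/u)$. For
$\tau\geq\frac34\log1.08$, the derivative of
$\log\big(\sinh((m+2)\tau)/\sinh((m+1)\tau)\big)$ lies between an absolute
constant $c>0$ and $1$. Hence
$$e^{-\ell}\leq\varphi_{m+1}(t)/\varphi_m(t)\leq e^{-c\ell}.$$
The left side of \eqref{eq:zuk} is therefore $\gg q^{-n/4}\min(\ell,1)$, and the
right side is $\ll nq^{3-n/2}\min(\ell,1)$. This is impossible for large $n$.
\end{proof}

\subsection{From closed paths to light summands}

\begin{defn}
A simple summand $Z$ of $Yf_b$ is \emph{$\epsilon$-light} if
$d_Z\leq\epsilon\,d_Y[b+1]$. The \emph{$\epsilon$-light mass} of $Yf_b$ is the
normalized trace of the projection onto all its $\epsilon$-light summands.
\end{defn}

\begin{lem}\label{lem:light}
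Let $Y\in B_t$, let $a$ be even with $0<2a<n$, and suppose that
$\mu=\dim\Hom(Y,Yf_a)$ is nonzero. Suppose $\dim\End(ZX)\leq R$ for all
$Z\in B_{t+n}$. Then there are $Y_1\in B_{t+n}$ and $a_1<n/2$ such that the
$(4R/\mu)^{1/6}$-light mass of $Y_1f_{a_1}$ is $\gg1$.
\end{lem}

\begin{proof}
Put $b=n-1-a/2$ and $\epsilon=(4R/\mu)^{1/2}$. A multiple of $S$ is an isometry
$f_a\to f_bX^2\overline{f_b}$. It induces an isometry from $\Hom(Y,Yf_a)$ into
$$\bigoplus_{Z,Z'}\Hom(Z,Yf_b)\otimes\Hom(Z',ZX^2)\otimes
\Hom(Y,Z'\overline{f_b}).$$
Push the maximally mixed state forward along this isometry. Let $x$ be the
$Y$-isotypic projection of $Yf_a$, so that $\tr x\gg q^{-a}$. Let $y$ be the
projection onto the $\epsilon$-light summands of $Yf_b$. By Lemma
\ref{lem:indep}, the probability that $Z$ is $\epsilon$-light is
$$\frac{\beta(x,y)}{\tr x}\ll\tr y+q^{-a/2}\sqrt{\frac{\tr y}{\tr x}}
\ll\sqrt{\tr y}.$$
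Reflecting the picture replaces $S$ by another uncappable unit vector, so the
same bound holds for $Z'$.

Counted with multiplicity, $Yf_b$ has at most $1/\epsilon$ summands which are
not $\epsilon$-light. Also $\dim\Hom(Z',ZX^2)\leq R$ by Cauchy-Schwarz. Thus the
subspace where neither $Z$ nor $Z'$ is $\epsilon$-light has dimension at most
$R/\epsilon^2=\mu/4$, and so has probability at most $1/4$. It follows that
$\tr y\gg1$.

Now write $b=b_1+b_2+b_3$ with each $b_i<n/2$. The object $Yf_b$ is a summand of
$Yf_{b_1}f_{b_2}f_{b_3}$ of normalized trace $\gg1$. The simple summands of the
latter correspond to three step paths $Y=Z_0,Z_1,Z_2,Z_3$, whose normalized
traces are products of the transition probabilities
$d_{Z_i}/(d_{Z_{i-1}}[b_i+1])$. With probability $\gg1$ this product is at most
$\epsilon$, and then one of its factors is at most $\epsilon^{1/3}$. So we may
take $Y_1=Z_{i-1}$ and $a_1=b_i$, for some $i$ and some value of $Z_{i-1}$.
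\end{proof}

\subsection{From light summands to branching}

For a state $\omega$ on a multimatrix algebra, let $H(\omega)$ be its von
Neumann entropy, with each minimal projection given weight $1$. For states
$\omega_i$ with probabilities $\pi_i$ and average $\bar\omega$, put
$$\chi=H(\bar\omega)-\sum_i\pi_iH(\omega_i).$$
If these states have densities $g_i$ and $\bar g$ with respect to any faithful
trace $\tr$, then
\begin{equation}\label{eq:holevo}
\chi=\sum_i\pi_i\tr(g_i\log g_i)-\tr(\bar g\log\bar g).
\end{equation}
The next lemma is a version of the entropy bound in \cite{PP}.

\begin{lem}\label{lem:entropy}
Let $\cN\subset\cM$ be a unital inclusion of multimatrix algebras, with
inclusion matrix $\Lambda$. Restricting the states from $\cM$ to $\cN$ decreases
$\chi$ by at most $2\log\|\Lambda\|$.
\end{lem}

\begin{proof}
By Perron-Frobenius there are positive vectors $\psi,\psi'$ with
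$\Lambda\psi'\leq\|\Lambda\|\psi$ and $\Lambda^T\psi\leq\|\Lambda\|\psi'$. View
them as central elements of $\cN$ and $\cM$. We claim that for every state
$\omega$ on $\cM$,
$$\big|H(\omega)+\omega(\log\psi')-H(\omega|_\cN)-\omega(\log\psi)\big|
\leq\log\|\Lambda\|.$$
The upper bound is monotonicity of relative entropy, with respect to the trace
with weights $\psi'$. For the lower bound, the inequality
$H(\sum_kt_k\eta_k)\leq-\sum_kt_k\log t_k+\sum_kt_kH(\eta_k)$ reduces us to a
pure state $\omega$, say on block $j$. Its restriction has rank at most
$\Lambda_{ij}$ on block $i$. Hence
$$H(\omega|_\cN)+\omega(\log\psi)\leq\log\sum_i\Lambda_{ij}\psi_i
\leq\log\big(\|\Lambda\|\psi'_j\big).$$
Now apply the claim to $\bar\omega$ and to each $\omega_i$. The terms which are
linear in the state cancel.
\end{proof}

\begin{lem}\label{lem:branch}
Let $Y\in B_t$, $2a<n$ and $2\leq s\leq n$. Suppose the $\epsilon$-light mass of
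$Yf_a$ is $\gg1$. Then the compression of $U_s(\Gamma)$ to $B_{t+n+1}$ has norm
$\gg(\epsilon+q^{4-2s})^{-1/2}$.
\end{lem}

\begin{proof}
Write the projection onto the $\epsilon$-light summands as a sum of minimal
projections $x_i$. Put $p_i=\tr x_i\leq\epsilon$, $p=\sum_ip_i\gg1$ and
$\pi_i=p_i/p$. Consider the states on $\End(Yf_{n-1})$ with densities
$$g_i=f_{n-1}\,x_i\,f_{n-1}/p_i .$$
The support of $g_i$ has normalized trace at most
$p_i[a+1][n-a]/[n]\ll p_i$, and $\bar g\leq1/p$. By \eqref{eq:holevo},
$$\chi\geq\sum_i\pi_i\log(1/p_i)-O(1).$$

Put $b=n+1-s$. A multiple of $S$ is an isometry $f_{n-1}\to f_bf_s$. It carries
our states to states on $\cM=\End(Yf_bf_s)$ without changing $\chi$. Their
restrictions to $\cN=\End(Yf_b)$ are $\beta(x_i,\,\cdot\,)/p_i$. By Lemma
\ref{lem:indep}, these have densities $g_i'$ with
$\|g_i'\|_2^2\ll1+q^{4-2s}/p_i$. For any density $g$ we have
$0\leq\tr(g\log g)\leq\log\|g\|_2^2$. So after restriction,
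$$\chi\leq\sum_i\pi_i\log\big(1+q^{4-2s}/p_i\big)+O(1).$$
The decrease is at least $-\log(\epsilon+q^{4-2s})-O(1)$. The inclusion matrix
of $\cN\subset\cM$ is a submatrix of $U_s(\Gamma)$ supported in $B_{t+n+1}$, so
Lemma \ref{lem:entropy} finishes the proof.
\end{proof}

\subsection{Iterating the two steps}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
The implied constants above do not depend on $s$. We choose $s$ to be a large
absolute constant, and then take $n$ large compared with $s$. Put
$$R(t)=\max\{\dim\End(Yf_i):Y\in B_t,\ i\leq s\}.$$
We always have $R(t)\leq[s+1]^2\leq\lambda^s$. By Lemma \ref{lem:seed},
$R(t)\geq(s+1)^4$ for $t\geq3n$.

Fix $t\geq3n$, and choose $Y$ and $i$ attaining $R=R(t)$. Put
$j=\lfloor(n-1)/(4s)\rfloor$. Jensen's inequality gives
$(U_i(\Gamma)^{2j})_{Y,Y}\geq R^j$. The polynomial $U_i^{2j}$ is a sum of at
most $(s+1)^{2j}$ polynomials $U_a$, with $a$ even and $2a<n$. So for one such
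$a$, necessarily positive,
$$\mu=\dim\Hom(Y,Yf_a)\geq R^{j/2}.$$

Put $R'=R(t+3n)$ and $\epsilon=(4R'/\mu)^{1/6}$. Let $\nu$ be the norm of the
compression of $U_s(\Gamma)$ to $B_{t+3n}$. This symmetric matrix has row sums
at most $R'$. By Lemmas \ref{lem:light} and \ref{lem:branch},
$$R'\geq\nu\gg(\epsilon+q^{4-2s})^{-1/2}.$$
If $\epsilon>q^{4-2s}$, then $R'^{13}\gg\mu\geq R^{j/2}$, and so
$R(t+3n)\geq R(t)^{\sqrt n}$. Since $R(t)\leq\lambda^s$, this can happen for only
$O(1+\log\log\lambda/\log n)$ consecutive values $t=3n,6n,\dots$. Hence there is
$$T\ll n\left(1+\frac{\log\log\lambda}{\log n}\right)$$
such that the compression of $U_s(\Gamma)$ to $B_T$ has norm $\nu\gg q^{s-2}$.

By Proposition \ref{prop:gap}, the spectrum other than $\pm\delta$ contributes at
most $(s+1)q^{3s/4}$ to this norm. For our choice of $s$, that is less than
$\nu/2$. So $\delta$ is an $\ell^2$ eigenvalue. By \eqref{eq:dirichlet} with
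$a=1$, its eigenvector is a multiple of $(d_Y)$. Thus $D<\infty$, and the graph
is finite. The part of $U_s(\Gamma)$ belonging to $\pm\delta$ has nonnegative
entries at most $[s+1]d_Yd_Z/D$. Therefore
$$q^{s-2}\ll\frac{[s+1]}{D}\sum_{Y\in B_T}d_Y^2\ll\frac{q^s\lambda^T}{D},$$
so that $D\ll\lambda^{T+1}$.
\end{proof}

\section{Integrality of braids}

In the next three sections, $\cC$ is any unitary fusion category, and $D$,
$\cB$, $F$ and $L$ are as in Subsection \ref{sec:center}.

\begin{prop}\label{prop:braids}
Fix a number field over which $\cB$ is defined. For simple objects
$Z_0,\dots,Z_m,W$ of $\cB$, the action of the pure braid group on
$\Hom(W,Z_0\cdots Z_m)$ is bounded at every finite place. Consequently, every
framed link labelled by objects of $\cB$ evaluates to an algebraic integer.
\end{prop}

\begin{proof}
Fix a finite place. The representation defines a local system $\cV$ on the space
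of distinct points $(z_0,\dots,z_m)$ in $\bbC$. It is unitary over $\bbC$, so
all its pullbacks are semisimple. The monodromy around any algebraic arc going
to infinity is a product of commuting full twists, so it has finite order. By
Selberg's lemma, there is a finite Galois cover on which the monodromy group is
torsion free. The pullback of $\cV$ then extends over a smooth projective
compactification $M$ of this cover. By Theorem \ref{thm:harmonic}(2), the
differentials $P_j$ descend to the configuration space and do not depend on
these choices.

Fix $j\geq1$, and let $Q$ be the function obtained by evaluating $P_j$ on the
vector field $\partial/\partial z_0$. Consider a divisor $z_i=z_l$ or
$z_i=\infty$, with $i,l\geq1$. Above its general point, the normalized branched
cover is smooth and maps to $M$. There, $\partial/\partial z_0$ lifts to a
holomorphic vector field tangent to the divisor. So $Q$ has no pole along these
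divisors, and it is a polynomial in $z_0$ and the variables
$$x_i=1/(z_0-z_i),\qquad 1\leq i\leq m.$$
Affine transformations of $\bbC$ preserve the isomorphism class of $\cV$, and
hence preserve $P_j$. So $Q$ is a homogeneous polynomial of degree $j$ in
$x_1,\dots,x_m$.

By naturality of the braiding, the local system induced on the divisor $z_1=z_2$
is, after a finite cover, the direct sum of the local systems with labels
$(Z_0,Z,Z_3,\dots,Z_m;W)$. Here $Z$ runs over the simple summands of $Z_1Z_2$,
with multiplicity. So setting $x_1=x_2$ in $Q$ gives the sum of the
corresponding polynomials.

Now fix $Z_0$ and $W$, and average over the other labels:
$$Q_m=\sum_{Z_1,\dots,Z_m}\frac{d_{Z_1}\cdots d_{Z_m}}{D^{2m}}\,
Q_{Z_0,\dots,Z_m;W}.$$
This is a symmetric polynomial. Since $(\sum_Zd_ZZ)^2=D^2\sum_Zd_ZZ$,
\begin{equation}\label{eq:collide}
Q_m(x_1,x_1,x_3,\dots,x_m)=Q_{m-1}(x_1,x_3,\dots,x_m).
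\end{equation}

Take $m>j(j+1)$, and write $Q_m$ as a polynomial $\Phi$ in the first $j$ power
sums. Evaluate it on the tuple containing $y_i$ with multiplicity
$k_i\in\{1,\dots,j+1\}$, for $1\leq i\leq j$, and zeros elsewhere. By
\eqref{eq:collide}, the value
$$\Phi\Big(\sum_ik_iy_i,\ \dots,\ \sum_ik_iy_i^j\Big)$$
does not depend on the $k_i$. It is a polynomial of degree at most $j$ in the
$k_i$ which vanishes at $k=0$, so it is identically zero. Taking all $k_i=1$
gives $\Phi=0$. Thus $Q_m=0$ for large $m$, and then for all $m$ by
\eqref{eq:collide}.

This holds for every $j$. A finite set of complex numbers whose positively
weighted power sums all vanish contains only $0$. So the cotangent vectors in
Theorem \ref{thm:harmonic}(1) kill $\partial/\partial z_0$, for every choice of
labels. By symmetry they vanish, and the monodromy is bounded.

It follows that all eigenvalues of braids are algebraic integers. Up to twists,
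a link is the closure of a braid $b$, and its value is
$\sum_Wd_W\operatorname{trace}(b\text{ acting on }\Hom(W,Z_0\cdots Z_m))$.
\end{proof}

\section{Dimensions divide the square of the global index}

We now prove Theorem \ref{thm:arith}(1). We put a $p$-adic norm on a planar
algebra of $\cC$, and measure how far this norm is from being self-dual. The
defect is at least as large as that of $d_Y$, and the killing property shows
that it is no larger than that of $D^2$.

\subsection{Tangles}

Let $G=\bigoplus_ZZ\overline Z$, summed over the simple objects of $\cB$. This
is a symmetrically self-dual object containing $1$, and $Y\subset F(G)$. Put
$$V^0_m=\Hom_\cB(1,G^m)\ \subset\ V_m=\Hom_\cC(1,F(G)^m).$$
Nested caps give a nondegenerate bilinear form $\langle\ ,\ \rangle$ on each of
these spaces. We identify $V_{2m}$ with $\End(F(G)^m)$, and view
$V_a\otimes V_b$ as a subspace of $V_{a+b}$.

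By a \emph{tangle} we mean a finite sum of oriented diagrams with crossings,
drawn in a disk with input holes. The strands are labelled by simple objects of
$\cB$, and meet each boundary circle in adjacent pairs $Z,\overline Z$. Tangles
act multilinearly on $V_\bullet$ and on $V^0_\bullet$. Since half-braidings are
natural, an input from $V_\bullet$ can be dragged underneath any strand. Hence
every tangle with several inputs equals an annular tangle applied to the tensor
product of the inputs. In particular, permutations of tensor factors are given
by annular tangles.

Let $z^0_m\in V^0_m\otimes V^0_m$ and $z_m\in V_m\otimes V_m$ be the copairings.
These are the projections onto the $1$-isotypic parts of $G^m$ and of $F(G)^m$.
By the killing property, $D^2z_m^0$ is a combination of tangles without inputs,
whose coefficients are algebraic integers.

\begin{lem}\label{lem:fg}
There is a finite set $\Sigma$ whose images under annular tangles span every
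$V_m$.
\end{lem}

\begin{proof}
Consider the linear maps between tensor products of the Hilbert spaces $V^0_m$
whose matrix coefficients are linear combinations of closed tangles. They are
closed under tensor products and adjoints, and they include the permutations.
They are closed under composition, by the killing property. By Tannaka-Krein
duality, they are exactly the intertwiners for a compact group $K$ acting
faithfully on $V^0_\bullet$.

We claim that $K$ is finite. Each element is an automorphism of the planar
algebra $V^0_\bullet$. It therefore gives a tensor autoequivalence of the fusion
category generated by $G$, and there are finitely many of these up to
isomorphism. An element giving the trivial class is induced by an automorphism
of $G$. Since it fixes all tangles, this is an algebra automorphism of each
$Z\overline Z$. The automorphism group of that algebra is finite, as it embeds
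in the group of invertible objects of $\cB$.

The spaces $V^0_m$ increase with $m$, so a single $V^0_{m_0}$ contains every
irreducible representation of $K$ which occurs in $V^0_\bullet$. Thus
$V^0_{m_0}$ generates $V^0_\bullet$ under annular tangles. Choose $m_1$ so that
$G^{m_1}$ contains every simple summand of every power of $G$. Then $V_m$ is
spanned by the vectors $F(g)v$, with $v\in V_{m_1}$ and
$g\in\Hom_\cB(G^{m_1},G^m)$. So we may take $\Sigma$ to be a basis of
$V^0_{m_0}\otimes V_{m_1}$.
\end{proof}

For later use, we note that there is a single $\pi\in\End(F(G)^{m_1})$ such
that, for all $m$,
\begin{equation}\label{eq:pi}
z_m=\sum_gF(g)\,\pi\,F(g)^*,
\end{equation}
where $g$ runs over a basis of $\Hom_\cB(G^{m_1},G^m)$ which is orthonormal for
$\Tr$. Indeed, choose one copy of each simple $Z$ in $G^{m_1}$. Let $\pi$ act on
that copy of $F(Z)$ as $d_Z$ times the $1$-isotypic projection, and as zero on
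the complement of these copies. Thus $z_m$ is a tangle with the two inputs
$z^0_{m+m_1}$ and $\pi$.

\subsection{Finding a multiplicative norm}

Fix a $p$-adic absolute value $|\cdot|$ on $\overline\bbQ$, and extend it to
$\bbC$. Let $\Bbbk$ be a metric ultrapower of this valued field, that is, the
bounded sequences modulo those tending to zero along a free ultrafilter. Let $O$
be its valuation ring. The field $\Bbbk$ is algebraically closed and spherically
complete, with value group $\mathbb R_{>0}$. So finite dimensional ultrametric
normed spaces over $\Bbbk$ have orthonormal bases, and the Hahn-Banach theorem
holds for them. Moreover $\Bbbk$ is countably saturated. This implies that
countably many polynomial inequalities $|f(x)|\leq1$ have a solution on a given
sphere whenever any finitely many of them do.

We extend scalars to $\Bbbk$, and write $x^M$ for $x^{\otimes M}$.

\begin{defn}
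A family of ultrametric seminorms on the spaces $V_m$ is \emph{admissible} if
the empty diagram has norm $1$, annular tangles are contractions, and
$\|x\otimes y\|\leq\|x\|\|y\|$.
\end{defn}

For an admissible family, all tangles are contractive multilinear maps. In
particular $|\langle x,y\rangle|\leq\|x\|\|y\|$, so the seminorms are norms. By
the killing property and \eqref{eq:pi},
\begin{equation}\label{eq:copairing}
\|z^0_m\|\leq|D|^{-2},\qquad\|z_m\|\leq|D|^{-2}\|\pi\|.
\end{equation}

\begin{lem}
An admissible family exists.
\end{lem}

\begin{proof}
In a fixed $V^0_m$, the pairings between tangles without inputs are link
invariants. They are integral by Proposition \ref{prop:braids}. The pairing is
nondegenerate on the span of these tangles, by unitarity. So their coordinates
are bounded. Hence closed tangles with one input from $\Sigma$ have bounded
values.

By Lemma \ref{lem:fg}, the tensor product of two elements of $\Sigma$ is a
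linear combination of annular tangles applied to elements of $\Sigma$. Fix these
finitely many relations. Using them repeatedly shows that a closed tangle with
$M$ inputs from $\Sigma$ has absolute value at most $A^M$, for some constant
$A$. After rescaling $\Sigma$, all these values lie in $O$. The gauges of the
$O$-modules spanned by all tangles with inputs from $\Sigma$ are then
admissible.
\end{proof}

By Zorn's lemma there is a minimal admissible family, and we fix one. The first
part of the next lemma follows Berkovich's argument for commutative Banach rings
\cite[Theorem 1.2.1]{Ber}.

\begin{lem}\label{lem:minimal}\mbox{}
\begin{enumerate}
\item We have $\|x\otimes y\|=\|x\|\|y\|$ for all $x$ and $y$.
\item If $|\langle x^M,y\rangle|\leq\|y\|$ for all $M\geq1$ and all $y$, then
$\|x\|\leq1$.
\end{enumerate}
\end{lem}

\begin{proof}
Permutations of tensor factors are isometric. It follows that
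$y\mapsto\lim_M\|y^M\|^{1/M}$ is admissible, and it is at most $\|y\|$. By
minimality, $\|y^M\|=\|y\|^M$. For $x\neq0$, the decreasing limit
$y\mapsto\lim_M\|x^M\otimes y\|/\|x\|^M$ is then admissible as well. So it
equals $\|y\|$, which proves (1).

For (2), let $\|z\|'$ be the infimum of $\max_i\|y_i\|$ over all expressions
$z=\sum_iT_i(x^{M_i}\otimes y_i)$, with $M_i\geq0$ and $T_i$ annular tangles.
The hypothesis ensures that $\|1\|'=1$, so this family is admissible. It is
dominated by the given one, and $\|x\|'\leq1$.
\end{proof}

\subsection{Comparing the norm with its dual}

For $z\in V_a\otimes V_a$, let $\|z\|_\otimes$ be the largest absolute value of
a coefficient of $z$ with respect to an orthonormal basis of $V_a$. Put
$\gamma=|p|^{-1/(p-1)}$, so that $|M!|\geq\gamma^{-M}$.

\begin{lem}\label{lem:apolar}
For $z\in V_a\otimes V_a\subset V_{2a}$, we have
$\|z\|_\otimes\leq\gamma\|z\|$.
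\end{lem}

\begin{proof}
Assume $\|z\|=1$. Let $x_i$ be the coordinates in an orthonormal basis, and let
$z_{ij}$ be the coefficients of $z$. Let $\cF$ be the $O$-span of the
polynomials $x\mapsto\langle x^M,y\rangle$ on $V_a$, where $M\geq0$ and
$\|y\|\leq1$. This is a graded $O$-algebra, closed under the derivatives
$\partial_i$.

Fix $r>1$. By Lemma \ref{lem:minimal}(2) and saturation, there are homogeneous
$g_1,\dots,g_l\in\cF$ of positive degree such that $\max_k|g_k(x)|>1$ whenever
$\|x\|=r$. By homogeneity, the inequalities $|g_k(x)|\leq1$ imply $\|x\|<r$. In
particular the $g_k$ have no common zero other than $0$. So the polynomial ring
is a finite module over $\Bbbk[g_1,\dots,g_l]$, with homogeneous generators
$b_1,\dots,b_e$, say.

The affinoid algebra of $\{x:|g_k(x)|\leq1\text{ for all }k\}$ is generated by
the same $b_\alpha$ as a module over the Tate algebra in $l$ variables. Its
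spectral radius is the supremum seminorm \cite[\S6.2]{BGR}. Applying this to
$x_i$ and taking homogeneous parts, we can write
\begin{equation}\label{eq:expand}
(x_i)^M=c_M\sum_\alpha b_\alpha\,g_{i,M,\alpha},\qquad
g_{i,M,\alpha}\in\cF,\quad|c_M|\leq Ar^M,
\end{equation}
with $A$ independent of $M$.

Define a bilinear form on polynomials by
$$(f,g)=\Big(\exp\Big(\sum_{i,j}z_{ij}\,\partial_i\otimes\partial_j\Big)
(f\otimes g)\Big)(0,0).$$
Different degrees are orthogonal. If $f=\langle x^M,y\rangle$ and
$g=\langle x^M,y'\rangle$, then $(f,g)$ is a sum of $M!$ closed tangles, each
with inputs $y$, $y'$ and $M$ copies of $z$. Hence $|(f,g)|\leq1$ for
$f,g\in\cF$.

We have $(x_if,g)=(f,\sum_jz_{ij}\partial_jg)$, and similarly on the other side.
So the values $(b_\alpha f,b_{\alpha'}g)$ are bounded for $f,g\in\cF$. Now
\eqref{eq:expand} gives
$$|M!|\,|z_{ij}|^M=\big|\big((x_i)^M,(x_j)^M\big)\big|\leq A'r^{2M},$$
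with $A'$ independent of $M$. Let $M\to\infty$, and then $r\to1$.
\end{proof}

Define the dual norm and the defect by
$$\|x\|^\vee=\sup_{y\neq0}\frac{|\langle x,y\rangle|}{\|y\|},\qquad
c=\inf_m\ \inf_{0\neq x\in V_m}\frac{\|x\|^\vee}{\|x\|}.$$
Contracting $x$ with a copairing returns $x$. So \eqref{eq:copairing} and Lemma
\ref{lem:apolar} show that $c>0$, and that
\begin{equation}\label{eq:central}
\|u\|\leq\gamma\,|D|^{-2}\|u\|^\vee\qquad\text{for all }u\in V^0_m.
\end{equation}

\begin{lem}\label{lem:defect}
We have $c\geq|D|^2/\gamma$.
\end{lem}

\begin{proof}
Fix $r>1$, and choose $\xi\in V_a$ with $\|\xi\|=1$ and $\|\xi\|^\vee\leq cr$.
Put $A=F(G)^a$. The map $y\mapsto\xi\otimes y$ is isometric, by Lemma
\ref{lem:minimal}(1). So the functional
$\xi\otimes y\mapsto\langle y,\xi\rangle$ extends to $V_{2a}$ with norm at most
$cr$. This gives $e\in\End(A)$ with
$$e\xi=\xi,\qquad\|e\|^\vee\leq cr,\qquad\|e\|\leq r.$$
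Let $Q\subset A$ be the sum of the generalized eigenobjects of $e$ whose
eigenvalues have absolute value less than $1$. As real numbers, $d_Q<d_A$.

For even $j$, let $E=\sum_{i=1}^jt_ie_i\in\End(A^j)$, where $e_i$ is $e$ acting
on the $i$-th factor and $|t_i|=1$. Partial traces are contractions, so
$\|E\|^\vee\leq cr$. For $y\in V_{aj}$, it follows that
$$\|Ey\|\leq r\|y\|,\qquad\|Ey\|^\vee\leq cr\|y\|.$$
The residue field is infinite. So we can choose the $t_i$ such that
$|\sum_it_i\alpha_i|=\max_i|\alpha_i|$ for all eigenvalues
$\alpha_1,\dots,\alpha_j$ of $e$. Then at most $\dim\Hom(1,Q^j)\leq d_Q^j$
eigenvalues of $E$ on $V_{aj}$ have absolute value less than $1$. Let
$N\leq d_A^j$ be the number of remaining eigenvalues.

Choose orthonormal bases $(y_k)$ and $(y_k')$ of $V_{aj}$ with $Ey_k=s_ky_k'$
and $r\geq|s_1|\geq|s_2|\geq\cdots$. Looking at the $N$-th exterior power of $E$
gives $|s_1\cdots s_N|\geq1$. Let $\kappa$ be the real number $2D^2$. Then at
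most $N/\kappa$ of $|s_1|,\dots,|s_N|$ are less than $r^{-\kappa}$. So the span
of the $y'_k$ with $|s_k|\geq r^{-\kappa}$ has codimension at most
$d_Q^j+d_A^j/(2D^2)$.

On the other hand, $\dim V^0_{aj}=\dim\End_\cB(G^{aj/2})\geq d_A^j/D^2$ by
Cauchy-Schwarz. For large $j$, our span therefore contains a nonzero
$u\in V^0_{aj}$. We can write $u=Ey$ with $\|y\|\leq r^\kappa\|u\|$, so
$\|u\|^\vee\leq cr^{\kappa+1}\|u\|$. Compare this with \eqref{eq:central}, and
let $r\to1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:arith}(1)]
Let $x\in\End(F(G))$ be a projection onto one copy of $Y$. For $y\in\End(F(G))$
we have $xyx=\alpha x$ for a scalar $\alpha$, and $|\alpha|\leq\|x\|\|y\|$.
Since $\Tr(xy)=\alpha d_Y$, we get $\|x\|^\vee\leq|d_Y|\|x\|$. By Lemma
\ref{lem:defect},
$$|d_Y|\geq c\geq|D|^2/\gamma.$$
Apply this to the object $Y^{\boxtimes j}$ of $\cC^{\boxtimes j}$, and let
$j\to\infty$. We get $|d_Y|\geq|D|^2$, at every finite place.
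\end{proof}

\section{Conjugates of dimensions are not small}

In a spherical fusion category, let $L$ be an algebra and $E$ a coalgebra, each
containing $1$ exactly once. Then $\Hom(E,L)$ is an algebra under convolution.
Let $\varepsilon(g)$ be the component of $g$ between the two copies of $1$,
normalized so that $\varepsilon(1)=1$.

The convolution algebra acts faithfully on $E\otimes L$, by
$(1\otimes m)(1\otimes g\otimes1)(\Delta\otimes1)$. Closing $E$ to the left and
$L$ to the right shows that the trace of this action is a multiple of
$\varepsilon$. So for each nonzero idempotent $g$, there is a nonzero object $W$
with
\begin{equation}\label{eq:weight}
\dim(E)\dim(L)\,\varepsilon(g)=\dim W.
\end{equation}
Neither convolution nor $\varepsilon$ involves the associator. We will change
the associator in a way which conjugates all the dimensions.

\begin{proof}[Proof of Theorem \ref{thm:arith}(2)]
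Take $L\in\cB$ as in Subsection \ref{sec:center}, and let $E$ be its dual
coalgebra. Both have dimension $D$. By adjunction,
$\Hom_\cB(E,L)=\Hom_\cC(F(E),1)$ as algebras. The counit of the summand
$Y\overline Y$ of $F(E)$ is an idempotent $g_Y$. Pairing it with the partial
trace of $\Delta$ gives $\varepsilon(g_Y)=d_Y^2/D$.

Let $\sigma\in\operatorname{Gal}(\overline\bbQ/\bbQ)$ have cyclotomic character
$l$. It determines an element $(l,f)$ of the profinite
Grothendieck-Teichm\"uller group \cite{Dri,Iha}. The defining relations of this
group say the following. If the pure braid actions in a braided category extend
to the profinite completions, then replacing the braiding $c$ and associator
$\alpha$ by
$$c\,(c^2)^{(l-1)/2}\qquad\text{and}\qquad\alpha\,f(c_{12}^2,c_{23}^2)$$
gives another braided category, with the same tensor product functor. By
Proposition \ref{prop:braids}, this applies to $\cB$ over a $p$-adic completion
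of its field of definition. Identify $\overline\bbQ_p$ with $\bbC$ over
$\overline\bbQ$, and call the result $\cB'$.

The triple product of $L$ is invariant under braids, because $L$ is commutative.
So $L$ is still an algebra in $\cB'$, and similarly $E$ is still a coalgebra.
The idempotent $g_Y$ and the number $\varepsilon(g_Y)$ are unchanged.

Etingof and Penneys \cite{EP} proved that a finite semisimple braided category
with simple unit is rigid, provided that $\Hom(-\otimes Z,1)$ is representable
for each $Z$ and the representing objects define an anti-equivalence. This
condition does not involve the associator, so $\cB'$ is rigid. It has a ribbon
structure with twists $\theta_Z^l=\sigma(\theta_Z)$. It has the same transparent
objects as $\cB$, so it is modular.

We now identify its dimensions. Let $S_2$ be its unnormalized $S$-matrix, let
$S_1$ be the $\sigma$-conjugate of that of $\cB$, and let
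$T=\operatorname{diag}(\theta_Z^l)$. The rows of either $S_i$ are multiples of
the distinct characters of the fusion ring. So $P=S_2S_1^{-1}$ is a monomial
matrix. By the balancing equation, each $TS_iT$ is a linear combination of
fusion matrices times the charge conjugation matrix. Hence the monomial matrix
$TPT^{-1}$ lies in the fusion algebra. Applying it to the unit shows that it is
a multiple of the fusion matrix of an invertible object.

Thus the row of $S_2$ at $1$ is proportional to the row of $S_1$ at an
invertible object. In other words, the dimensions in $\cB'$ are the numbers
$\sigma(d_Z)$, up to a character of the universal grading group. Changing the
pivotal structure by this character gives a spherical structure with dimensions
exactly $\sigma(d_Z)$.

Now \eqref{eq:weight} in $\cB'$ says that $d_Y^2/D=\sigma(d_W/D^2)$, where
$d_W\geq1$ is the dimension of a nonzero object of $\cB$. Every conjugate of $D$
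is at least $1$. So
$$\sigma^{-1}(d_Y)^2=\sigma^{-1}(D)\,d_W/D^2\geq1/D^2.\qedhere$$
\end{proof}

\section{Bounding the supertransitivity}

We return to the subfactor of Subsection \ref{sec:graphs}, and $|\cdot|$ is
again the usual absolute value.

\begin{prop}\label{prop:lower}
Suppose the subfactor has finite depth, and let $h$ be the degree of $\lambda$.
For $n$ larger than an absolute constant,
$$\log D\gg\frac{n^2}{\log n}\,\max\Big(1,\frac{\log\lambda}{h}\Big).$$
\end{prop}

\begin{proof}
The dimensions of the even vertices form a normalized eigenvector for a simple
eigenvalue $\lambda$ of an integer matrix. So they lie in $\bbQ(\lambda)$, and
so does $D$. For each embedding $\sigma$ of this field, we have
$|\sigma(d_Y)|\leq d_Y$, and hence $1\leq\sigma(D)\leq D$.

Write $\sigma(\lambda)=(q_\sigma+q_\sigma^{-1})^2$. Since $\sigma(\lambda)>0$,
we may take either $q_\sigma\geq1$ or $|q_\sigma|=1$. Put
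$$\eta=\frac1h\sum_\sigma\log|q_\sigma|\ \geq\ \frac{\log q}{h}.$$
This is the Weil height of $q^2$. Amoroso and Zannier \cite{AZ} proved that the
height of a nonzero algebraic number of bounded degree over an abelian extension
of $\bbQ$ is bounded away from $0$, unless the number is a root of unity. Since
$\lambda$ is cyclotomic, $\eta\gg1$.

Let $\mathcal P$ be the set of primes in $(n/2,n]$, and let
$r=\#\mathcal P\gg n/\log n$. For $k\in\mathcal P$, the object $f_{k-1}$ is an
even vertex of dimension $[k]$, and it is a summand of $f_{k-1}f_{k-1}$. So
Theorem \ref{thm:arith} applies to it. The identity
$$[k][k'+1]-[k+1][k']=[k-k']$$
and Euclid's algorithm show that these quantum integers are pairwise coprime.
Hence their product divides $D^2$. Taking norms,
\begin{equation}\label{eq:norms}
\frac1h\sum_\sigma\sum_{k\in\mathcal P}\log|\sigma[k]|\leq2\log D.
\end{equation}

If $q_\sigma\geq1$, then $\sigma[k]\geq q_\sigma^{k-1}$. Otherwise
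$|\sigma[k]|=|\sin k\vartheta/\sin\vartheta|$ for some angle $\vartheta$. For
distinct $k,k'\in\mathcal P$, choose $0\leq u,v\leq n$ with $uk-vk'=1$. Then
$|\sin\vartheta|\leq u|\sin k\vartheta|+v|\sin k'\vartheta|$. So
$|\sigma[k]|\geq1/(2n)$ for all but at most one $k\in\mathcal P$. For that one,
Theorem \ref{thm:arith}(2) gives $|\sigma[k]|\geq1/D$.

Substituting in \eqref{eq:norms}, we find
$$r\big((n/2-1)\eta-\log2n\big)\leq3\log D.$$
Since $\eta\gg1$, the left side is $\gg n^2\eta/\log n$ for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The standard invariant is not Temperley-Lieb, so the supertransitivity is a
finite number $n-1$. Since $\log\log\lambda>\log\log4>0$, we may assume that $n$
is large. Then the subfactor has finite depth, by Theorem \ref{thm:upper}. Put
$m=\min(h,\log\lambda)$. Comparing Theorem \ref{thm:upper} with Proposition
\ref{prop:lower} gives
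$$n\ll m\,(\log n+\log\log\lambda).$$
So either $n\ll m\log\log\lambda$, or $n\ll m\log n$. In the second case
$n\ll m\log(2m)\ll m\log\log\lambda$ as well. This proves both bounds.
\end{proof}

\end{document}
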